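\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}[1]{\langle #1\rangle}

\begin{document}

\title{Approximating Quantum Partition Functions\\ via Correlation Decay on Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that exponential decay of correlations yields a deterministic classical FPTAS for the partition function of a quantum system on a planar graph or a two-dimensional lattice. It also yields local thermal expectation values in polynomial time. The result holds at any fixed temperature, for bounded-degree local Hamiltonians of spins or fermions. The terms need not commute or be free of a sign problem, and no zero-free region is assumed. To our knowledge, the best previous running time under this hypothesis was quasi-polynomial, even on the square lattice.

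The main component is an algorithm that approximates a quantum partition function on a graph of treewidth $k$ in time $2^{O(k)}\poly(n/\eps)$, with no assumption on correlations. It rests on a representation of the high-temperature Gibbs operator as an average of positive operators over a subcritical percolation. Following the scheme of Yin and Zhang for classical counting, we run this algorithm on balls of logarithmic radius, which in a planar graph have logarithmic treewidth.
\end{abstract}

\section{Introduction}
The equilibrium behavior of a quantum system on $n$ sites is described by its \emph{partition function}
\[
Z=\tr e^{-\beta H},\qquad H=\sum_{a}h_a,
\]
and its \emph{Gibbs state} $e^{-\beta H}/Z$. Here $\beta$ is the inverse temperature, and each Hermitian term $h_a$ acts on a bounded number of sites. If all terms are diagonal, $Z$ is the partition function of a classical spin system. In general it is not a sum of nonnegative local weights. An FPTAS is a deterministic classical algorithm that computes $Z$ within a factor $1\pm\eps$ in time polynomial in the input size and $1/\eps$.

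For classical systems, decay of correlations is one of the main sources of such algorithms. Weitz~\cite{Wei06} obtained an FPTAS from decay on a tree of self-avoiding walks. Yin and Zhang~\cite{YZ13} showed that on planar graphs, decay on the input graph is enough. A ball of radius $O(\log n)$ then determines each marginal to sufficient accuracy. That ball has treewidth $O(\log n)$, so an algorithm whose running time is single-exponential in the treewidth handles it in polynomial time. We study the following question:

\begin{quote}
Does decay of correlations imply a polynomial-time classical algorithm for a quantum partition function?
\end{quote}

\paragraph{Approximation.}
An FPTAS is known at sufficiently high temperature~\cite{MH21}. Harrow, Mehraban and Soleimanifar~\cite{HMS20} gave a quasi-polynomial algorithm when $Z$ has no complex zeros near the segment $[0,\beta]$, and Yao, Yin and Zhang~\cite{YYZ22} obtained polynomial time from zero-freeness. The implication from decay of correlations to zero-freeness was proved in~\cite{HMS20} for classical Hamiltonians and left open for quantum ones.

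Decay of correlations is known to imply locality. A local expectation value is determined up to $1/\poly(n)$ by the terms within distance $O(\log n)$~\cite{KGKRE14,BK19,CMTW25}. On the square lattice this leaves a quantum system on $\Theta(\log^2n)$ sites, and diagonalizing it takes time $n^{O(\log n)}$.

\paragraph{Small treewidth.}
A tensor network of bounded degree, treewidth $k$ and bond dimension $\chi$ can be contracted in time $\chi^{O(k)}\poly(n)$~\cite{MS08}. Moln\'ar, Schuch, Verstraete and Cirac~\cite{MSVC15}, building on Hastings~\cite{Has06}, approximate Gibbs states with $\chi=(n/\eps)^{O(\beta)}$. At fixed $\beta$ this gives time $(n/\eps)^{O(k)}$, which on a ball of logarithmic radius is again $n^{O(\log n)}$. The obstacle is the product $k\log(n/\eps)$ in the exponent.

\subsection{Our results}
We replace that product by the sum $k+\log(n/\eps)$, and thereby answer the question affirmatively in two dimensions. At every fixed $\beta$ we obtain the following.
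\begin{itemize}
\item On graphs of treewidth $k$, the partition function can be approximated in time $2^{O(k)}\poly(n/\eps)$ (Theorem~\ref{thm:fpt}).
\item On planar graphs, on apex-minor-free graphs, and for finite-range interactions on $\mathbb Z^2$, decay of correlations implies an FPTAS. It also implies a polynomial-time algorithm for local expectation values (Theorem~\ref{thm:main}).
\end{itemize}
The second statement covers, for example, frustrated Heisenberg magnets and the doped Hubbard model at any fixed temperature at which they satisfy the hypothesis. In that regime, quantum computers have no superpolynomial advantage for these two tasks.

The hypothesis is the uniform clustering condition of Brand\~ao and Kastoryano~\cite{BK19}, weakened by a polynomial prefactor. In this form it does not imply zero-freeness. For instance, it holds vacuously on a disjoint union of squares of side $\log n$, even for a model below its critical temperature.

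The exponent of our running time depends on $\beta$ and on the correlation length, and we have not optimized it. On $\mathbb Z^\nu$ with $\nu\ge3$ we obtain only $\exp(O(\log^{\nu-1}(n/\eps)))$, so the question remains open there.

\paragraph{Technical contributions.}
We write $e^{-\beta H}$ as a product of a constant number of high-temperature factors and expand each factor into clusters of terms, as in~\cite{Has06,MSVC15}. Those works discard clusters with more than $O(\log(n/\eps))$ terms. A separator of size $k$ may still meet $k$ of the remaining clusters, which explains the product in the exponent. We instead bound the \emph{total} size of the clusters meeting each separator.

These constraints overlap, and the usual expansion has signs, so a union bound does not control the error relative to $Z$. We therefore resum the expansion until every summand is a positive operator. Each vector then defines a probability distribution on sets of terms that is dominated by subcritical percolation, and the union bound holds in the semidefinite order. The truncated sum is evaluated by dynamic programming.

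\subsection{Related work}
The combination of correlation decay with local treewidth is due to Yin and Zhang~\cite{YZ13}, who treat classical Holant problems over a fixed finite domain. The graph theory behind it goes back to~\cite{RS84,Bak94,Epp00,DH04}.

Our positive representation is an operator analogue of the random-cluster representation~\cite{FK72}, and its positivity is proved by Dobrushin's induction for polymer models~\cite{Dob96}. Bakshi, Liu, Moitra and Tang~\cite{BLMT24} found another positive decomposition of high-temperature Gibbs states, into product states; see~\cite{PZC26,Kia26} for later developments. We use positivity only for one factor of the product, so $\beta$ itself need not be small.

The passage from decay of correlations to locality uses Hastings' quantum belief propagation~\cite{Has07} in the manner of~\cite{BK19,CMTW25}. That step is not new, but we prove the version we need. Efficient algorithms for chains at every fixed temperature appear in~\cite{KAA21}. Midha et al.~\cite{MZMAG26} contract tensor network states in polynomial time under a convergent loop expansion.

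\section{Models and statement of results}

\subsection{Local Hamiltonians}
Fix integers $d,\kappa\ge2$ and $\Delta\ge1$, and put $D=\kappa\Delta$. An \emph{instance} consists of a graph $G$ on a set $V$ of $n$ sites, each carrying a space $\mathbb C^d$, and a Hamiltonian $H=\sum_{a\in E}h_a$. The term $h_a$ is Hermitian, has operator norm at most $1$, and is supported on a nonempty clique $S_a$ of $G$ with $|S_a|\le\kappa$. Every site lies in at most $\Delta$ supports. Thus $|E|\le\Delta n$, and each support meets at most $D$ supports, including itself.

We also allow \emph{fermionic} instances, in which each site carries $\log_2d$ modes. There, an operator supported on $S$ always means an even polynomial in the creation and annihilation operators of the modes in $S$. In both settings, operators with disjoint supports commute.

The number $\beta>0$ and the real and imaginary parts of all matrix entries are rational. We omit factors polynomial in their bit length from running times. Constants in $O(\cdot)$ may depend on $d,\kappa,\Delta$.

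For $\Lambda\subseteq V$, let $H_\Lambda$ be the sum of the terms with $S_a\subseteq\Lambda$, viewed as an operator on the whole space. Put
\[
Z(\Lambda)=\tr e^{-\beta H_\Lambda},\qquad
\ev{O}_\Lambda=\frac{\tr(Oe^{-\beta H_\Lambda})}{Z(\Lambda)}.
\]
Then $Z(V)=Z$ and $Z(\emptyset)=d^n$. A \emph{local observable} is a Hermitian operator of norm at most $1$ supported on at most $\kappa$ sites, which need not be adjacent.

We write $X\preceq Y$ if $Y-X$ is positive semidefinite. In that case each ordered eigenvalue of $X$ is at most the corresponding eigenvalue of $Y$. In particular, for Hermitian $X$ and $U$,
\begin{equation}\label{eq:weyl}
\bigl|\log\tr e^{-\beta(X+U)}-\log\tr e^{-\beta X}\bigr|\le\beta\|U\|.
\end{equation}

\subsection{Correlation decay}
Distances are measured in $G$, and $B_r(v)$ is the set of sites within distance $r$ of $v$.

\begin{definition}[Decay of correlations]\label{def:decay}
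A family of instances has \emph{decay of correlations} at $\beta$ if there are constants $C,c,\xi>0$ with the following property. For every instance, every $\Lambda\subseteq V$, and all operators $X,Y$ whose supports are at distance at least $r\ge1$,
\[
\bigl|\ev{XY}_\Lambda-\ev{X}_\Lambda\ev{Y}_\Lambda\bigr|\le Cn^c\,\|X\|\,\|Y\|\,e^{-r/\xi}.
\]
\end{definition}

For spins it suffices to check operators supported inside $\Lambda$. Indeed, the normalized partial trace over $V\setminus\Lambda$ does not increase norms, and it is multiplicative on operators with disjoint supports.

\subsection{Local treewidth and planarity}
A \emph{tree decomposition} of $G$ is a tree with a \emph{bag} $X_t\subseteq V$ at each node $t$. Every edge must lie in some bag, and the nodes whose bags contain a given site must form a nonempty subtree. The \emph{treewidth} $\tw(G)$ is the least possible size of the largest bag, minus one. A decomposition with at most $n$ bags, each of size $O(\tw(G)+1)$, can be found in time $2^{O(\tw(G))}\poly(n)$~\cite{RS95}.

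A family of graphs has \emph{linear local treewidth} if $\tw(G[B_r(v)])=O(r)$ uniformly over its members $G$, their sites $v$, and $r\ge1$. An \emph{apex graph} is a graph that becomes planar after deleting one vertex.

\begin{theorem}[\cite{RS84,Epp00,DH04}]
Planar graphs have linear local treewidth. So does every family that excludes a fixed apex graph as a minor.
\end{theorem}

The same holds if $V\subseteq\mathbb Z^2$ and every edge has length at most a fixed integer $R$. A ball of radius $r$ then lies in a square of side $2Rr+1$, and strips of $R+1$ consecutive columns serve as bags.

\subsection{Main results}
Throughout, $0<\eps<1$, and all algorithms are deterministic and classical.

\begin{theorem}\label{thm:fpt}
For every instance and every $\beta>0$, the partition function can be computed within a factor $1\pm\eps$ in time
\[
\exp\Bigl(O\Bigl((1+\beta)\Bigl(\tw(G)+\log\frac{(2+\beta)n}{\eps}\Bigr)\Bigr)\Bigr).
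\]
For fixed $\beta$ this is $2^{O(\tw(G))}\poly(n/\eps)$.
\end{theorem}

\begin{theorem}\label{thm:main}
Fix $\beta>0$ and a family of instances whose graphs have linear local treewidth. If the family has decay of correlations at $\beta$, then there is an FPTAS for $Z$. Moreover, for every local observable $O$, the value $\ev{O}_V$ can be computed within additive error $\eps$ in time $\poly(n/\eps)$.
\end{theorem}

\section{Structure of high-temperature Gibbs operators}
In this section we express $e^{-\tau H}$, for small $\tau$, as an average of positive operators. Fix
\begin{equation}\label{eq:constants}
p=2^{-D-2},\qquad 0<\tau\le\tau_0=2^{-4D-5}.
\end{equation}

Two terms are \emph{adjacent} if their supports meet. This defines the connected components of a set of terms. A set $F\subseteq E$ is \emph{rooted} at $X\subseteq V$ if each component of $F$ contains a term whose support meets $X$.

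\begin{lemma}\label{lem:count}
At most $2^{\Delta|X|+Ds}$ sets of at most $s$ terms are rooted at $X$. They can be listed in time polynomial in this bound and $n$.
\end{lemma}
\begin{proof}
Order $E$ and explore $F$ as follows. Take the first untested term that meets $X$ or is adjacent to a term already found in $F$, test whether it belongs to $F$, and repeat. This finds all of $F$ after at most $\Delta|X|+Ds$ tests. The string of answers, padded with zeros to that length, determines $F$.
\end{proof}

For $T\subseteq E$, define as in~\cite{Has06,KGKRE14}
\[
W_T=\sum_{F\subseteq T}(-1)^{|T\setminus F|}\exp\Bigl(-\tau\sum_{a\in F}h_a\Bigr).
\]
Each $W_T$ is Hermitian, and M\"obius inversion gives $e^{-\tau H}=\sum_{T\subseteq E}W_T$. If no support in $T$ meets a support in $T'$, then $W_{T\cup T'}=W_TW_{T'}$.

Expanding the exponentials shows that $W_T$ is the sum of $\frac{(-\tau)^\ell}{\ell!}h_{a_1}\cdots h_{a_\ell}$ over all words whose set of letters is exactly $T$. Therefore
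\begin{equation}\label{eq:W}
p^{-|T|}\|W_T\|\le\Bigl(\frac{e^\tau-1}{p}\Bigr)^{|T|}\le\Bigl(\frac{2\tau_0}{p}\Bigr)^{|T|}=\Bigl(\frac{1}{4\cdot8^{D}}\Bigr)^{|T|}.
\end{equation}

\begin{definition}
For $A\subseteq E$, let
\[
\Xi_A=\sum_{T\subseteq A}p^{-|T|}W_T,\qquad \pi(A)=p^{|A|}(1-p)^{|E\setminus A|}.
\]
\end{definition}

The operator $\Xi_A$ is Hermitian and is supported on the union of the supports in $A$. It is the product of the operators $\Xi_\gamma$ over the components $\gamma$ of $A$, and $\Xi_\emptyset=I$. A random set with law $\pi$ contains $T$ with probability $p^{|T|}$, so
\begin{equation}\label{eq:average}
e^{-\tau H}=\sum_{A\subseteq E}\pi(A)\,\Xi_A.
\end{equation}

\begin{lemma}\label{lem:positive}
For every $A\subseteq E$, the operator $\Xi_A$ is positive definite, and for every $a\in E\setminus A$,
\[
\tfrac12\,\Xi_A\preceq\Xi_{A\cup\{a\}}\preceq2\,\Xi_A.
\]
\end{lemma}
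\begin{proof}
We use induction on $|A|$. Adding terms one at a time, the induction hypothesis gives
\begin{equation}\label{eq:chain}
0\prec\Xi_{A'}\preceq2^{|A\setminus A'|}\,\Xi_A\qquad\text{for all }A'\subseteq A.
\end{equation}
For a set $\gamma$ of terms, let $N(\gamma)$ be the set of terms whose supports meet a support in $\gamma$. Then $\gamma\subseteq N(\gamma)$ and $|N(\gamma)|\le D|\gamma|$. Group the sets $T\subseteq A\cup\{a\}$ that contain $a$ according to the component $\gamma$ of $T$ containing $a$. This gives
\[
\Xi_{A\cup\{a\}}-\Xi_A=\sum_{\substack{\gamma\subseteq A\cup\{a\}\text{ connected}\\ a\in\gamma}}p^{-|\gamma|}\,W_\gamma\,\Xi_{A\setminus N(\gamma)}.
\]
In each summand the two operators have disjoint supports, so they commute, and the second is positive. By~\eqref{eq:chain},
\[
\pm W_\gamma\,\Xi_{A\setminus N(\gamma)}\preceq\|W_\gamma\|\,\Xi_{A\setminus N(\gamma)}\preceq\|W_\gamma\|\,2^{D|\gamma|}\,\Xi_A.
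\]
Each $\gamma$ is rooted at $S_a$, so at most $2^{D+Ds}\le4^{Ds}$ of them have size $s\ge1$. With~\eqref{eq:W} we obtain
\[
\pm\bigl(\Xi_{A\cup\{a\}}-\Xi_A\bigr)\preceq\sum_{s\ge1}\frac{4^{Ds}\,2^{Ds}}{(4\cdot8^D)^s}\;\Xi_A=\tfrac13\,\Xi_A.\qedhere
\]
\end{proof}

\section{Truncation along a tree decomposition}
Fix a tree decomposition of $G$ with at most $n$ bags, each of size at most $k$, and an integer $K\ge1$.

\begin{definition}[Light sets]
A set $A\subseteq E$ is \emph{light} if, for every bag $X$, the components of $A$ that meet $X$ contain at most $K$ terms in total. The \emph{truncated Gibbs operator} is
\[
M=\sum_{A\text{ light}}\pi(A)\,\Xi_A.
\]
\end{definition}

\begin{lemma}\label{lem:truncate}
With $\delta=n2^{\Delta k-K}$, we have $(1-\delta)e^{-\tau H}\preceq M\preceq e^{-\tau H}$.
\end{lemma}
\begin{proof}
Fix a unit vector $\phi$. By~\eqref{eq:average} and Lemma~\ref{lem:positive},
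\[
\mu(A)=\frac{\pi(A)\,\ev{\phi|\Xi_A|\phi}}{\ev{\phi|e^{-\tau H}|\phi}}
\]
is a probability distribution on subsets of $E$. The ratio $\ev{\phi|M|\phi}/\ev{\phi|e^{-\tau H}|\phi}$ is the $\mu$-probability that $A$ is light. It suffices to show that this probability is at least $1-\delta$.

Condition on the membership of all terms other than $a$. By Lemma~\ref{lem:positive}, the conditional probability that $a\in A$ is at most $2p/(2p+1-p)\le2p$. Hence $\mu(F\subseteq A)\le(2p)^{|F|}$ for every $F\subseteq E$.

Suppose that $A$ violates the condition at a bag $X$. Stop the exploration of Lemma~\ref{lem:count} once it has found $K$ terms of $A$. These form a set rooted at $X$. A union bound over bags and rooted sets now gives
\[
\mu(A\text{ is not light})\le n\,2^{\Delta k+DK}(2p)^K=n\,2^{\Delta k-K}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:trace}
Let $m=\lceil\beta/\tau_0\rceil$, $\tau=\beta/m$ and $K=\Delta k+\lceil\log_2(4mn/\eps)\rceil$. Then
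\[
(1-\eps/4)\,Z\le\tr M^m\le Z.
\]
\end{corollary}
\begin{proof}
Here $\delta\le\eps/(4m)$. By Lemma~\ref{lem:truncate}, each ordered eigenvalue of $M$ lies between $1-\delta$ and $1$ times the corresponding eigenvalue of $e^{-\tau H}$. Take $m$th powers and sum.
\end{proof}

\section{Counting algorithms}
We first compute $\tr M^m$ for spins, then account for fermionic signs, and finally apply the resulting algorithm to balls. The summands below may be complex. This causes no difficulty, because Corollary~\ref{cor:trace} has already bounded the truncation error.

\subsection{Fixed-parameter tractable algorithm}

\paragraph{The setup.}
Compute a tree decomposition with $k=O(\tw(G)+1)$, and take $m,\tau,K$ as in Corollary~\ref{cor:trace}. We call $j\in\{1,\dots,m\}$ a \emph{slice} and read slices cyclically.

A \emph{cluster} $\gamma$ is either a nonempty connected set of terms or a single site with no terms. Let $V(\gamma)$ be its set of sites and $|\gamma|$ its number of terms. We view $\Xi_\gamma$ as a matrix on $V(\gamma)$, equal to $I$ when $|\gamma|=0$. Every $A\subseteq E$ partitions $V$ into clusters, namely its components and the sites that it does not touch.

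A \emph{piece} is a triple $(\gamma,\alpha,\alpha')$, where $\gamma$ is a cluster and $\alpha,\alpha'\in[d]^{V(\gamma)}$ are basis states. Its weight is
\[
w(\gamma,\alpha,\alpha')=\Bigl(\frac{p}{1-p}\Bigr)^{|\gamma|}\ev{\alpha|\Xi_\gamma|\alpha'}.
\]
Lemma~\ref{lem:positive} gives $\|\Xi_\gamma\|\le2^{|\gamma|}$, so $|w|\le1$. For spins, inserting a basis between consecutive factors of $M^m$ gives
\begin{equation}\label{eq:sum}
\frac{\tr M^m}{(1-p)^{m|E|}}=\sum_{\substack{A_1,\dots,A_m\text{ light}\\ \sigma_1,\dots,\sigma_m\in[d]^V}}\ \prod_{j=1}^m\ \prod_{\gamma\text{ cluster of }A_j}w\bigl(\gamma,\sigma_j|_{V(\gamma)},\sigma_{j+1}|_{V(\gamma)}\bigr).
\end{equation}

We rewrite this sum as a classical spin system. A \emph{label} of a site $v$ is a sequence of $m$ pieces $(\gamma_j,\alpha_j,\alpha'_j)$ such that $v\in V(\gamma_j)$ and $\alpha'_j(v)=\alpha_{j+1}(v)$ for all $j$. A labeling of a bag is \emph{admissible} if, for every slice $j$:
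\begin{enumerate}
\item the $j$th pieces of any two sites of the bag are equal or have disjoint site sets;
\item the distinct pieces among them contain at most $K$ terms in total.
\end{enumerate}
A labeling of $V$ is \emph{valid} if it is admissible on every bag.

\begin{lemma}\label{lem:labels}
Valid labelings are in bijection with the summation indices of~\eqref{eq:sum}. Each bag has at most $2^{O(mK)}$ admissible labelings, and they can be listed in time $2^{O(mK)}\poly(n)$.
\end{lemma}
\begin{proof}
Given $(A_j,\sigma_j)_j$, label each site by the pieces of~\eqref{eq:sum} that contain it. This labeling is valid because every $A_j$ is light.

Conversely, take a valid labeling and a slice $j$. Suppose that the $j$th piece of $v$ contains a term $a$ with $u,v\in S_a$. Since $S_a$ is a clique, $u$ and $v$ share a bag. Their $j$th pieces both contain $u$, so they are equal. By connectivity, all sites of a piece carry that same piece.

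The $j$th pieces therefore partition $V$. They are the clusters of the union $A_j$ of their term sets, and condition~2 says that $A_j$ is light. Their states $\alpha$ combine into some $\sigma_j\in[d]^V$. By the definition of a label, their states $\alpha'$ combine into $\sigma_{j+1}$. The two constructions are mutually inverse.

For the count, fix a bag $X$ and a slice. The terms in the pieces of $X$ form a set of size at most $K$ rooted at $X$, and this set determines the clusters. These clusters cover at most $k+\kappa K$ sites. By Lemma~\ref{lem:count} there are at most
\[
\bigl(2^{\Delta k+DK}d^{\,2(k+\kappa K)}\bigr)^m=2^{O(mK)}
\]
admissible labelings, and this description lists them.
\end{proof}

\paragraph{The recursion.}
Order the sites, and \emph{charge} each piece to its first site. For a label $x_v$ of $v$, let $f_v(x_v)$ be the product of the weights of those of its $m$ pieces that are charged to $v$. The right side of~\eqref{eq:sum} is the sum of $\prod_vf_v(x_v)$ over all valid labelings $x$.

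Root the tree, and let $\mathrm{top}(v)$ be the highest node whose bag contains $v$. Let $L_t$ be the list of admissible labelings of $X_t$. For $x\in L_t$, define
\begin{equation}\label{eq:dp}
F_t(x)=\prod_{v:\,\mathrm{top}(v)=t}f_v(x_v)\ \prod_{t'\text{ child of }t}\ \sum_{\substack{y\in L_{t'}\\ y=x\text{ on }X_t\cap X_{t'}}}F_{t'}(y).
\end{equation}
Let $I_t$ be the set of sites $v$ for which $\mathrm{top}(v)$ lies in the subtree of $t$. The subtrees of distinct children of $t$ share only sites of $X_t$. By induction, $F_t(x)$ is therefore the sum of $\prod_{v\in I_t}f_v$ over the extensions of $x$ that are admissible on all bags in the subtree of $t$. Summing $F_t$ at the root gives~\eqref{eq:sum}.

\paragraph{The algorithm.}
List all $L_t$, compute each piece weight to absolute accuracy $2^{-b}$, and evaluate~\eqref{eq:dp} exactly on the rounded weights. Output the real part of the sum at the root, multiplied by $(1-p)^{m|E|}$.

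\begin{proof}[Proof of Theorem~\ref{thm:fpt} for spins]
The sum~\eqref{eq:sum} has at most $(2^{|E|}d^n)^m$ summands. Each is a product of at most $mn$ weights of modulus at most $1$, so rounding changes it by at most $2mn2^{-b}$ when $2^b\ge mn$. Since $Z\ge e^{-\beta|E|}$, some $b=O(mn+\log(1/\eps))$ makes the total rounding error at most $\eps Z/4$. Corollary~\ref{cor:trace} then gives the required accuracy.

A cluster with at most $K$ terms requires $2^{O(K)}$ exponentials of matrices of dimension at most $d^{\kappa K}$. Their Taylor series give the weights in time $2^{O(K)}\poly(b)$. The recursion takes $2^{O(mK)}\poly(n)$ operations on numbers with $\poly(m,n,b)$ bits. As $m=O(1+\beta)$, this is the stated running time.
\end{proof}

\subsection{Fermionic signs}
For fermions, the summands of~\eqref{eq:sum} acquire signs. We track them with Grassmann variables, as in the usual coherent-state path integral.

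\begin{proof}[Proof of Theorem~\ref{thm:fpt} for fermions]
Use the occupation basis. For each mode $i$ and slice $j$, introduce anticommuting generators $\psi_{i,j}$ and $\bar\psi_{i,j}$. For a basis state $\alpha$, let $\bar\psi_j^{\,\alpha}$ be the product of the $\bar\psi_{i,j}$ over the occupied modes in increasing order. Let $\psi_j^{\,\alpha}$ be the product of the $\psi_{i,j}$ in decreasing order. The \emph{kernel} of an even operator $Y$ in slice $j$ is
\[
\sum_{\alpha,\alpha'}\ev{\alpha|Y|\alpha'}\;\bar\psi_j^{\,\alpha}\,\psi_{j+1}^{\,\alpha'}.
\]
It contains only even monomials. It does not depend on the order of the modes, since basis states and monomials change sign together. For two even operators on disjoint sets of modes, the kernel of the product is the product of the kernels. To see this, order one set before the other.

Discard the pieces in which $\alpha$ and $\alpha'$ have different parity, as they have weight zero. Multiply the weight of each remaining piece in slice $j$ by $\bar\psi_j^{\,\alpha}\psi_{j+1}^{\,\alpha'}$. The new weights commute. For a valid labeling their product, apart from the powers of $p/(1-p)$, is
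\[
\prod_{j}\ev{\sigma_j|\Xi_{A_j}|\sigma_{j+1}}\,\bar\psi_j^{\,\sigma_j}\psi_{j+1}^{\,\sigma_{j+1}}
=(-1)^{|\sigma_1|}\prod_j\ev{\sigma_j|\Xi_{A_j}|\sigma_{j+1}}\prod_{(i,j)\text{ occupied}}\psi_{i,j}\bar\psi_{i,j},
\]
where $|\sigma_1|$ is the number of occupied modes. Include the factor $(-1)^{|\sigma_1(v)|}$ in $f_v$. The correct summand is then obtained by deleting all pairs $\psi_{i,j}\bar\psi_{i,j}$. Such a pair commutes with everything, so in~\eqref{eq:dp} we may move its members together and delete it as soon as both are present.

It remains to check that table entries stay small. First remove from each $L_t$ the labelings that do not extend to a valid labeling. They are found by one upward and one downward pass of the Boolean version of~\eqref{eq:dp}. Let $Q_t$ be the intersection of $X_t$ with its parent's bag, or the empty set at the root. We claim that the unpaired generators in $F_t(x)$ are determined by the labels on $Q_t$.

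Every edge leaving $I_t$ ends in $Q_t$. The labels on $Q_t$ specify all pieces that meet $Q_t$, and every other piece lies wholly inside or wholly outside $I_t$. So for every site and slice, these labels determine whether the piece there is charged to $I_t$. A generator with index $(i,j)$, for a mode $i$ at $v$, is unpaired only if exactly one of the pieces at $v$ in slices $j-1$ and $j$ is charged to $I_t$. The union of these two pieces is connected, so one of them meets $Q_t$, and that piece specifies $\sigma_j(v)$. This proves the claim.

Thus every entry and every inner sum in~\eqref{eq:dp} is a scalar times a single monomial. The bounds on time and precision are unchanged.
\end{proof}

\subsection{FPTAS from correlation decay}
The algorithm uses decay of correlations only through the following two properties. For $v\in\Lambda$, put
\[
R(\Lambda,v)=\log Z(\Lambda)-\log Z(\Lambda\setminus\{v\}).
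\]

\begin{definition}
A family has \emph{free-energy mixing} at $\beta$ if, for some constants $C,c,\xi>0$, all $\Lambda\subseteq V$ and all distinct $u,v\in\Lambda$,
\[
|R(\Lambda,v)-R(\Lambda\setminus\{u\},v)|\le Cn^ce^{-\dist(u,v)/\xi}.
\]
It has \emph{local indistinguishability} at $\beta$ if, for some such constants, every local observable $O$ and every $r\ge1$,
\[
|\ev{O}_V-\ev{O}_{N_r}|\le Cn^ce^{-r/\xi},
\]
where $N_r$ is the set of sites within distance $r$ of the support of $O$.
\end{definition}

\begin{theorem}\label{thm:local}
Fix $\beta>0$ and a family of instances whose graphs have linear local treewidth.
\begin{enumerate}
\item Free-energy mixing at $\beta$ implies an FPTAS for $Z$.
\item Local indistinguishability at $\beta$ implies that $\ev{O}_V$ can be computed within additive error $\eps$ in time $\poly(n/\eps)$, for every local observable $O$.
\item Local indistinguishability at every $\beta'\in(0,\beta]$, with the same constants, implies an FPTAS for $Z$.
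\end{enumerate}
\end{theorem}
\begin{proof}
(1) Enumerate the sites as $v_1,\dots,v_n$, and put $\Lambda_i=\{v_1,\dots,v_i\}$. Then
\[
\log Z=n\log d+\sum_{i=1}^nR(\Lambda_i,v_i).
\]
Let $r=\max\{1,\lceil\xi\log(4Cn^{c+2}/\eps)\rceil\}$ and $B_i=B_r(v_i)$. Deleting the sites of $\Lambda_i\setminus B_i$ one at a time gives
\[
|R(\Lambda_i,v_i)-R(\Lambda_i\cap B_i,v_i)|\le n\cdot Cn^ce^{-r/\xi}\le\frac{\eps}{4n}.
\]
Sites outside $B_i$ cancel from the ratio $Z(\Lambda_i\cap B_i)/Z(\Lambda_{i-1}\cap B_i)$. It is therefore a ratio of two partition functions on $G[B_i]$, a graph of treewidth $O(\log(2n/\eps))$. Theorem~\ref{thm:fpt} computes both within a factor $1\pm\eps/(16n)$ in time $\poly(n/\eps)$. Output $d^n$ times the product of the $n$ estimated ratios. Its logarithm is within $\eps/2$ of $\log Z$.

(2) For some $r=O(\log(2n/\eps))$ we have $|\ev{O}_V-\ev{O}_{N_r}|\le\eps/4$. The set $N_r$ is a union of at most $\kappa$ balls of radius $r$, so each component of $G[N_r]$ lies in a ball of radius $\kappa(2r+1)$. Turning the support of $O$ into a clique raises the treewidth by at most $\kappa$. The resulting graph has treewidth $O(r)$.

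Let $g(s)=\log\tr\exp(-\beta H_{N_r}+sO)$. Then $g'(0)=\ev{O}_{N_r}$, and $|g''|\le1$ by Duhamel's formula and H\"older's inequality. For $s=\min\{\eps,\beta\}$, the quotient $(g(s)-g(0))/s$ is within $\eps/2$ of $g'(0)$. Theorem~\ref{thm:fpt}, with $\Delta+1$ in place of $\Delta$ and the extra term $-(s/\beta)O$, computes this quotient within $\eps/4$ in polynomial time.

(3) Let $u(x)$ be the expectation of $H$ in its Gibbs state at inverse temperature $x\beta$. Then
\[
\log Z=n\log d-\beta\int_0^1u(x)\,dx,\qquad |u'(x)|\le\beta|E|^2.
\]
A Riemann sum with $\poly(n/\eps)$ points gives $\log Z$ within $\eps/4$. At each point, apply (2) to the Hamiltonian $xH$ and each observable $h_a$, with error at most $\eps/(4\beta|E|)$.
\end{proof}

\section{Correlation decay}
We now derive both properties from Definition~\ref{def:decay}, which completes the proof of Theorem~\ref{thm:main}. We then verify free-energy mixing for a specific model and collect some consequences. In this section $\beta$ is fixed, and constants may depend on it.

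\subsection{From decay of correlations to locality}
We use the Lieb--Robinson bound~\cite{LR72,NS06} in the following form. Let $H'$ be a sum of the terms $h_a$ with coefficients in $[0,1]$, and let $X(t)=e^{itH'}Xe^{-itH'}$. If $X$ is supported on $S$, and $Y$ is supported at integer distance at least $r\ge1$ from $S$, then
\begin{equation}\label{eq:LR}
\|[X(t),Y]\|\le2\|X\|\,\|Y\|\,|S|\,\frac{(2D|t|)^r}{r!}.
\end{equation}
To obtain these constants, let $\ell(S,t)$ be the supremum of $\|[X(t),Y]\|$ over operators $X$ of norm $1$ supported on $S$. For $t\ge0$, iterate $r$ times the standard inequality
\[
\ell(S,t)\le\ell(S,0)+2\sum_{a:\,S_a\cap S\ne\emptyset}\int_0^t\ell(S_a,t')\,dt'.
\]
Chains of fewer than $r$ terms do not reach the support of $Y$, and there are at most $|S|D^r$ chains of $r$ terms. Negative $t$ is symmetric.

\begin{lemma}[Quantum belief propagation, after~\cite{Has07}]\label{lem:qbp}
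Let $H_0$ and $U$ be the sums of two disjoint sets of terms, where every term of $U$ contains the site $v$. For each integer $r\ge1$ there are operators $\eta,\eta_r$ of norm at most $e^{\beta\Delta/2}$ such that
\[
e^{-\beta(H_0+U)}=\eta\,e^{-\beta H_0}\eta^\dagger,\qquad\|\eta-\eta_r\|=O(ne^{-r/\xi_1}),
\]
where $\xi_1=\max\{2,\,2e^2D\beta/\pi\}$. The operator $\eta_r$ is supported on $B_{r+1}(v)$. It depends only on $U$ and on the terms of $H_0$ contained in that ball.
\end{lemma}
\begin{proof}
Let
\[
f(t)=\frac{4}{\pi\beta}\sum_{j\ge1\text{ odd}}\frac{e^{-j\pi|t|/\beta}}{j}.
\]
Termwise integration shows that $f$ is a probability density, that $\int_{|t|>T}f\le e^{-\pi T/\beta}$, and that
\[
\int f(t)e^{i\omega t}\,dt=\sum_{j\ge1\text{ odd}}\frac{8}{j^2\pi^2+\beta^2\omega^2}=\frac{\tanh(\beta\omega/2)}{\beta\omega/2}.
\]
Put $H_s=H_0+sU$ and $\Phi_s=\int f(t)e^{itH_s}Ue^{-itH_s}\,dt$. Then $\Phi_s$ is Hermitian with $\|\Phi_s\|\le\Delta$, and
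\[
\frac{d}{ds}e^{-\beta H_s}=-\frac\beta2\bigl(\Phi_se^{-\beta H_s}+e^{-\beta H_s}\Phi_s\bigr).
\]
Indeed, in an eigenbasis of $H_s$ with eigenvalues $\lambda_i$, both sides have entries $U_{ij}(e^{-\beta\lambda_i}-e^{-\beta\lambda_j})/(\lambda_i-\lambda_j)$, read as a limit when $\lambda_i=\lambda_j$. Let $\eta(s)$ solve $\eta'(s)=-\frac\beta2\Phi_s\eta(s)$ with $\eta(0)=I$. Then $\eta=\eta(1)$ satisfies the stated identity and norm bound.

Define $\Phi_{s,r}$ and $\eta_r$ in the same way after deleting from $H_0$ all terms not contained in $B_{r+1}(v)$. The support of $U$ has at most $D$ sites and lies in $B_1(v)$. Each deleted term is at distance at least $r$ from it. By Duhamel's formula and~\eqref{eq:LR}, the two time evolutions of $U$ differ in norm by at most
\[
|t|\cdot|E|\cdot2\Delta D\,\frac{(2D|t|)^r}{r!}.
\]
For $|t|\le T=r/(2e^2D)$ the last factor is at most $e^{-r}$, so this expression is at most $\Delta^2ne^{-r/2}$. Hence
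\[
\|\Phi_s-\Phi_{s,r}\|\le\Delta^2ne^{-r/2}+2\Delta e^{-\pi T/\beta}.
\]
Comparing the two differential equations gives $\|\eta-\eta_r\|\le\frac\beta2e^{\beta\Delta/2}\sup_s\|\Phi_s-\Phi_{s,r}\|$.
\end{proof}

\begin{proposition}\label{prop:mixing}
Decay of correlations at $\beta$ implies free-energy mixing and local indistinguishability at $\beta$.
\end{proposition}
\begin{proof}
Write $\approx$ for equality up to an error $O(ne^{-r/\xi_1}+n^ce^{-r/\xi})$.

Let $u,v\in\Lambda$ be distinct. By~\eqref{eq:weyl}, the difference $R(\Lambda,v)-R(\Lambda\setminus\{u\},v)$ is at most $2\beta\Delta$ in absolute value. So we may assume that $\dist(u,v)\ge3r+2$ for an integer $r\ge1$. Put $\Lambda_0=\Lambda\setminus\{u,v\}$, and abbreviate $H_{\Lambda_0}$ to $H_0$ and $\ev{\cdot}_{\Lambda_0}$ to $\ev{\cdot}$. Let $U_u$ and $U_v$ be the sums of the terms of $H_\Lambda$ containing $u$ and $v$, respectively. No term contains both sites.

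Apply Lemma~\ref{lem:qbp} to the pairs $(H_0,U_u)$, $(H_0,U_v)$ and $(H_0+U_u,U_v)$, obtaining $\eta$, $\zeta$ and $\tilde\zeta$. The balls $B_{r+1}(u)$ and $B_{r+1}(v)$ are at distance at least $r$. Therefore $\zeta$ and $\tilde\zeta$ have the same local approximation $\zeta_r$, and $Y=\zeta_r^\dagger\zeta_r$ commutes with $\eta_r$. With $X=\eta_r^\dagger\eta_r$, we get
\[
\frac{Z(\Lambda\setminus\{v\})}{Z(\Lambda_0)}=\ev{\eta^\dagger\eta}\approx\ev{X},\qquad
\frac{Z(\Lambda\setminus\{u\})}{Z(\Lambda_0)}=\ev{\zeta^\dagger\zeta}\approx\ev{Y},
\]
and
\[
\frac{Z(\Lambda)}{Z(\Lambda_0)}=\ev{\eta^\dagger\tilde\zeta^\dagger\tilde\zeta\eta}\approx\ev{XY}\approx\ev{X}\ev{Y}.
\]
The last step is decay of correlations. By~\eqref{eq:weyl}, all three ratios lie in $[e^{-2\beta\Delta},e^{2\beta\Delta}]$. Taking logarithms gives
\[
R(\Lambda,v)-R(\Lambda\setminus\{u\},v)=\log\frac{Z(\Lambda)\,Z(\Lambda_0)}{Z(\Lambda\setminus\{u\})\,Z(\Lambda\setminus\{v\})}\approx0.
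\]
Choosing $r$ as large as possible proves free-energy mixing.

Next let $O$ be a local observable, and let $u\in\Lambda$ be at distance at least $2r+1$ from its support. Now take $\Lambda_0=\Lambda\setminus\{u\}$, and define $\eta$, $X$ and $\ev{\cdot}$ from this $\Lambda_0$ as before. The supports of $O$ and $\eta_r$ are at distance at least $r$, so
\[
\ev{O}_\Lambda\,\ev{\eta^\dagger\eta}=\ev{\eta^\dagger O\eta}\approx\ev{OX}\approx\ev{O}\ev{X}\approx\ev{O}\ev{\eta^\dagger\eta}.
\]
Since $\ev{\eta^\dagger\eta}\ge e^{-\beta\Delta}$, we have $\ev{O}_\Lambda\approx\ev{O}_{\Lambda\setminus\{u\}}$. Deleting the at most $n$ sites outside $N_{2r}$ one at a time proves local indistinguishability. The same deletion argument applies to $N_{2r+1}$.
\end{proof}

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:mixing} and parts (1) and (2) of Theorem~\ref{thm:local}.

\subsection{The transverse-field Ising model}
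Fix $0<\Gamma\le1$ and $0<J\le1$. On a rectangular grid, consider
\begin{equation}\label{eq:tfim}
H=-\sum_{uv}J_{uv}\,\sigma^z_u\sigma^z_v-\Gamma\sum_v\sigma^x_v,\qquad0\le J_{uv}\le J,
\end{equation}
where $\sigma^x,\sigma^z$ are Pauli matrices. The Trotter formula represents this model as a limit of zero-field ferromagnetic Ising models, with spins $s_v(t)$ indexed by a site $v$ and a time $t\in[0,\beta]$.

Let $J_c=J_c(\beta,\Gamma)$ be the critical coupling for spontaneous magnetization in the uniform model on $\mathbb Z^2$. Bj\"ornberg and Grimmett~\cite{BG09} proved that for $J<J_c$ the two-point function $\mathbb E[s_u(t)s_v(t')]$ of that model decays exponentially in the distance between $u$ and $v$.

\begin{proposition}\label{prop:tfim}
If $J<J_c$, the instances~\eqref{eq:tfim} have free-energy mixing at $\beta$.
\end{proposition}
\begin{proof}
Let $u,v\in\Lambda$ with $\dist(u,v)\ge3$. In $H_\Lambda$, multiply the couplings at $u$ by $x$ and those at $v$ by $y$. Let $g(x,y)$ be the logarithm of the resulting partition function. The field on a decoupled site contributes a constant factor, so
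\[
R(\Lambda,v)-R(\Lambda\setminus\{u\},v)=\int_0^1\!\!\int_0^1\partial_x\partial_y\,g\,dx\,dy.
\]
The integrand is a sum, over at most $16$ pairs of edges $uu'$ and $vv'$, of
\[
J_{uu'}J_{vv'}\int_0^\beta\!\!\int_0^\beta\mathrm{Cov}\bigl(s_u(t)s_{u'}(t),\,s_v(t')s_{v'}(t')\bigr)\,dt\,dt'.
\]
For a zero-field Ising ferromagnet, the inequalities of Griffiths and Lebowitz~\cite{Gri67,Leb74} state that
\[
0\le\mathrm{Cov}(s_1s_2,s_3s_4)\le\mathbb E[s_1s_3]\,\mathbb E[s_2s_4]+\mathbb E[s_1s_4]\,\mathbb E[s_2s_3],
\]
and that two-point functions increase with the couplings. Both statements pass to the Trotter limit. Each two-point function here is thus at most that of the uniform model on $\mathbb Z^2$, between sites at distance at least $\dist(u,v)-2$. The result of~\cite{BG09} completes the proof.
\end{proof}

\subsection{Algorithmic implications}

\begin{corollary}
Fix $\beta>0$.
\begin{enumerate}
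\item The instances~\eqref{eq:tfim} admit an FPTAS for every fixed $J<J_c$ with $J\le1$.
\item For every instance on a planar graph, $Z$ can be computed within a factor $1\pm\eps$ in time $2^{O(\sqrt n)}\poly(1/\eps)$.
\item For every instance on a planar graph, $\frac1n\log Z$ can be computed within additive error $\eps$ in time $2^{O(1/\eps)}\poly(n)$.
\item For finite-range interactions on $\mathbb Z^\nu$, $\nu\ge2$, with decay of correlations, $Z$ can be computed within a factor $1\pm\eps$ in time $\exp(O(\log^{\nu-1}(2n/\eps)))$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Proposition~\ref{prop:tfim} and Theorem~\ref{thm:local}. Part (2) follows from Theorem~\ref{thm:fpt}, since planar graphs have treewidth $O(\sqrt n)$.

For (3) we use Baker's layering~\cite{Bak94}. Divide each component of $G$ into breadth-first layers, and let $q=\lceil2\beta\Delta/\eps\rceil$. Each support lies within two consecutive layers. For some residue modulo $q$, cutting after every layer in that residue class therefore destroys at most $|E|/q$ terms. By~\eqref{eq:weyl}, deleting them changes $\log Z$ by at most $\eps n/2$. The cut graph has treewidth $O(q)$, so Theorem~\ref{thm:fpt} applies.

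For (4), repeat the proof of Theorem~\ref{thm:local}(1), using that a ball of radius $r$ has treewidth $O(r^{\nu-1})$.
\end{proof}

For the model in part (1), Bravyi~\cite{Bra15} gave a randomized approximation scheme at all temperatures. The scheme above is deterministic.

\end{document}
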